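\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title[Geometric law for the Efimov eigenvalues]{Geometric law for the Efimov eigenvalues of two identical fermions and a third particle}
\author{Claude}
\date{Autonomous unpublished manuscript}

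\begin{document}

\begin{abstract}
We study two identical fermions of unit mass and a third particle of mass $m$ in dimension three. The pair potentials are bounded and decay like $|x|^{-b}$ with $b>2$, and each fermion has a zero-energy resonance with the third particle. For $m<m_*\simeq(13.607)^{-1}$ we determine the asymptotics of the individual Efimov eigenvalues. If the potentials are spherically symmetric, then in each angular momentum sector where the effect occurs they satisfy $E_{l,n}=-c_l\,e^{-2\pi n/s_l}(1+O(e^{-\sigma n}))$, which proves Efimov's geometric law. Without any assumption of symmetry or sign, they agree with the eigenvalues of a solvable model up to an exponentially small relative error, and their counting function is $\mathcal C(m)|\log|z||+O(1)$. We also show that at the critical mass $m=m_*$ the negative eigenvalues are finite in number. The same proof gives the geometric law for three identical bosons.
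\end{abstract}

\maketitle

\section{Introduction}

Three quantum particles in $\R^3$ may have infinitely many bound states even though the forces are of short range and no pair can bind. This happens when two or three of the pairs have a zero-energy resonance, as Efimov found in 1970 (\cite{Ef1}, \cite{Ef2}; see \cite{NE} for a review). His most characteristic prediction is that the energies form an asymptotically geometric sequence,
\begin{equation}\label{law}
\lim_{n\to\infty}\frac{E_{n+1}}{E_n}=e^{-2\pi/s},
\end{equation}
with an exponent $s$ which is fixed by the masses and the statistics alone. The physical derivation replaces the potentials by boundary conditions and separates the variables in hyperspherical coordinates. This leads to an attractive inverse square potential in the hyperradius, which has to be supplemented by a boundary condition at the origin.

For Schr\"odinger operators with pair potentials, the existence of infinitely many eigenvalues was proved by Yafaev \cite{Ya}, and by variational methods by Ovchinnikov and Sigal \cite{OS} and Tamura \cite{Ta1}. Sobolev \cite{So} and Tamura \cite{Ta2} showed that the number $N(z)$ of eigenvalues below $z<0$ is asymptotic to a multiple of $|\log|z||$. This determines $\log|E_n|$ up to an error $o(n)$, which is much weaker than \eqref{law}. The law itself has been established for zero-range interactions, by Minlos and Faddeev \cite{MF} and, with a three-body hard core, by Fermi, Ferretti and Teta \cite{FFT} (see also \cite{AHW}). It is also known for zero-range models in the Born--Oppenheimer approximation (see \cite{BFT} and the references there). For pair potentials it has, to our knowledge, remained unproved; see the introduction of \cite{BFT}. Recent results on lattices, such as \cite{La}, also concern the leading term of $N(z)$.

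The system of two identical fermions of mass one and a third particle of mass $m$ was treated by Basti and Teta \cite{BT}. For nonpositive, spherically symmetric potentials decaying like $|x|^{-b}$, $b>3$, they proved that $N(z)\sim\mathcal C(m)|\log|z||$ if $m<m_*\simeq(13.607)^{-1}$, and that $N(z)$ is bounded if $m>m_*$. They also gave an upper and a lower bound for $\mathcal C(m)$. The case $m=m_*$ is not covered by their theorem.

In this paper we prove the geometric law for this system. For spherically symmetric potentials, the negative spectrum consists of one asymptotically geometric sequence for each active angular momentum, with an exponentially small relative error, and of finitely many other eigenvalues. More generally, for $b>2$ and without conditions on sign or symmetry, the eigenvalues are asymptotic, one by one, to those of a solvable operator. It follows that $N(z)=\mathcal C(m)|\log|z||+O(1)$. We also prove that there is no Efimov effect at $m=m_*$, and we find the asymptotics of $\mathcal C(m)$ as $m\to0$. With small changes the proof gives \eqref{law} for three identical bosons.

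We work in position space and do not use the Faddeev equations. The hyperangular eigenfunctions of the zero-range problem are those of the physics literature (\cite{Ef2}, \cite{KM}). We multiply them by a Jastrow-type factor built from the resonance function, and obtain approximate eigenfunctions of the true hyperangular operator. Together with a compactness argument, this gives an upper bound for $N(z)$ with a bounded remainder. Next we show that the solutions of $H\psi=0$ select a self-adjoint boundary condition for Efimov's hyperradial equation, by an argument familiar from elliptic theory on cylindrical ends (cf.\ \cite{LM}). Gluing these solutions to Bessel functions produces an eigenvalue of $H$ near each eigenvalue of the model, and the upper bound leaves room for only finitely many others. This last scheme follows Hassell and Marshall \cite{HM}, who obtained a bounded remainder and a geometric law for one-body potentials asymptotically homogeneous of degree $-2$. Their theorem does not apply here, since the three-body potential does not decay along the collision planes.

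In section \ref{s:main} we fix the notation and state the results. Section \ref{s:two} contains the two-particle estimates. In section \ref{s:ang} we analyse the hyperangular operator and bound $N(z)$ from above. Section \ref{s:zero} is devoted to the zero-energy solutions. Theorem \ref{th1} is proved in section \ref{s:proof}, and the bosonic case in section \ref{s:bos}.

\section{Notation and main result}\label{s:main}

Let $q_1,q_2\in\R^3$ be the positions of the fermions and $q_3$ that of the third particle. We denote by $H$ the operator obtained from
\[
-\tfrac12\Delta_{q_1}-\tfrac12\Delta_{q_2}-\tfrac1{2m}\Delta_{q_3}+v(q_1-q_3)+v(q_2-q_3)+v_{12}(q_1-q_2)
\]
by removing the centre of mass. It acts in the space of functions in $L^2(\R^6)$ which are antisymmetric under the exchange of $q_1$ and $q_2$. We put $\mu=m/(m+1)$ and make the following assumptions.

\begin{itemize}
\item[$(A_1)$] $v$ and $v_{12}$ are real, $v_{12}$ is even, and $|v(x)|+|v_{12}(x)|\le C(1+|x|)^{-b}$ with $b>2$.
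\item[$(A_2)$] $h=-\frac1{2\mu}\Delta+v\ge0$ in $L^2(\R^3)$, and $h$ has a zero-energy resonance: there is a solution $\varphi\in H^2_{\rm loc}$ of $h\varphi=0$ with $|x|\varphi(x)\to1$ as $|x|\to\infty$.
\item[$(A_3)$] There is $c_0>0$ such that $h_{12}=-\Delta+v_{12}\ge-c_0\Delta$ on odd functions.
\end{itemize}

\begin{remark}
The hypotheses of \cite[Theorem 1]{BT} imply these. There a resonance is a fixed point $\phi$ of $|v|^{1/2}g_0|v|^{1/2}$, where $g_0=(-\frac1{2\mu}\Delta)^{-1}$, with $(|v|^{1/2},\phi)\ne0$. A multiple of $g_0|v|^{1/2}\phi$ is then a solution as in $(A_2)$. Moreover $v_{12}$ is there spherically symmetric and $h_{12}\ge0$ in $L^2(\R^3)$. An odd function $f$ has no $s$-wave component, so $\langle f,h_{12}f\rangle\ge2\int|f|^2|x|^{-2}$. Since $|v_{12}|\le C|x|^{-2}$, this gives $(A_3)$.
\end{remark}

By $(A_1)$, $H$ is self-adjoint on the antisymmetric functions in $H^2(\R^6)$. For $z<0$ let $N(z)$ be the dimension of its spectral subspace for $(-\infty,z)$. This number is finite (proposition \ref{p:upper}). We write $E_1\le E_2\le\dots$ for the negative eigenvalues, repeated according to multiplicity.

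We now define the exponents. For an integer $l\ge0$ and $\nu<1$, let $g_{l,\nu}$ be the solution on $[0,\pi/2)$ of
\begin{equation}\label{g}
-g''+\frac{l(l+1)}{\cos^2\alpha}\,g=\nu g,\qquad g'(0)=-1,\qquad g(\alpha)=O(\cos^{l+1}\alpha)\ \text{ as }\alpha\to\tfrac\pi2,
\end{equation}
and set
\begin{equation}\label{lam}
\gamma=\arccos\frac1{m+1},\qquad \lambda_l(\nu)=\frac{g_{l,\nu}(\gamma)}{\sin\gamma\cos\gamma}.
\end{equation}
For instance, with $\theta=\pi/2-\gamma$,
\begin{equation}\label{lam1}
\lambda_1(-s^2)=\frac{s\cosh s\theta-\cot\theta\,\sinh s\theta}{(1+s^2)\sinh(\pi s/2)\sin\theta\cos\theta}.
\end{equation}
Letting $s\to0$ we obtain the function
\[
\lambda_1(0)=\Lambda(m)=\frac{2(m+1)^2}{\pi}\Big(\frac1{\sqrt{m(m+2)}}-\arcsin\frac1{m+1}\Big),
\]
by which the critical mass is defined in \cite{BT}. The next definition is justified by lemma \ref{l:lam}.

\begin{definition}
For odd $l$, $m_l$ is the unique mass for which $\lambda_l(0)=1$. Thus $m_*=m_1>m_3>\dots$ and $m_l\to0$. We put $I=\{l\text{ odd}:m\le m_l\}$. For $l\in I$, $s_l$ is the unique $s\ge0$ such that $\lambda_l(-s^2)=1$. Finally,
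\[
\mathcal C(m)=\frac1{2\pi}\sum_{l\in I}(2l+1)s_l .
\]
\end{definition}

Note that $s_l=0$ if and only if $m=m_l$.

It remains to describe the solvable model. Let $\E=\bigoplus_{l\in I}\E_l$, where $\E_l$ is the space of spherical harmonics of degree $l$. Let $d=\dim\E$, and let $S$ be the operator equal to $s_l$ on $\E_l$. The solutions $f:\R\to\E$ of $f''+S^2f=0$ form a space $\Z$ of dimension $2d$. On $\Z$ the Wronskian
\[
W(f,g)=\langle f',g\rangle-\langle f,g'\rangle
\]
is a nondegenerate skew-Hermitian form. A subspace $\Lag\subset\Z$ is \emph{Lagrangian} if it equals its $W$-orthogonal complement $\Lag^\perp$. Consider the differential expression
\begin{equation}\label{model}
e^{-2t}\Big(-\frac{d^2}{dt^2}-S^2\Big)\qquad\text{in }L^2(\R,e^{2t}dt;\E).
\end{equation}
With $\rho=e^t$ this is Efimov's hyperradial operator $-\partial_\rho^2-\rho^{-1}\partial_\rho-S^2\rho^{-2}$. Each component is in the limit circle case at $t=-\infty$ and in the limit point case at $t=+\infty$. Hence every $f$ in the maximal domain has a boundary value $f_0\in\Z$, defined by $\lim_{t\to-\infty}W(f-f_0,g)=0$ for all $g\in\Z$. The self-adjoint realizations of \eqref{model} are the operators $H_\Lag$ given by the condition $f_0\in\Lag$, with $\Lag$ Lagrangian (see, e.g., \cite{We}). We denote by $\tilde E_1\le\tilde E_2\le\dots$ the eigenvalues of $H_\Lag$ in $[-1,0)$, repeated according to multiplicity.

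\begin{theorem}\label{th1}
Assume $(A_1)$, $(A_2)$, $(A_3)$. Then the following holds, with constants $\sigma>0$ which may depend on $m$ and on the potentials.
\begin{enumerate}[i)]
\item For $m\ge m_*$, including $m=m_*$, $H$ has finitely many negative eigenvalues.

\item For $m<m_*$ there are a Lagrangian subspace $\Lag$ and an integer $n_0$ such that
\begin{equation}\label{match}
E_{n+n_0}=\tilde E_n\big(1+O(|\tilde E_n|^{\sigma})\big),\qquad n\to\infty.
\end{equation}

\item For $m<m_*$,
\begin{equation}\label{count}
N(z)=\mathcal C(m)\,|\log|z||+O(1),\qquad z\to0^-.
\end{equation}
Moreover $\mathcal C(m)\sim\frac{\Omega^3}{6\pi}(2m)^{-3/2}$ as $m\to0$, where $\Omega e^\Omega=1$.

\item Let $v$ and $v_{12}$ be spherically symmetric, and let $l$ be odd with $m<m_l$. Then the distinct negative eigenvalues $E_{l,1}<E_{l,2}<\dots$ of $H$ in the subspace of total angular momentum $l$ satisfy, for some $c_l>0$,
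\begin{equation}\label{geo}
E_{l,n}=-c_l\,e^{-2\pi n/s_l}\big(1+O(e^{-\sigma n})\big).
\end{equation}
For large $n$ their multiplicity in this subspace is exactly $2l+1$. On the orthogonal complement of these subspaces $H$ has finitely many negative eigenvalues.

\item Let $m_3<m<m_*$, with no assumption of spherical symmetry. Then there are $a_0,a_1,a_2>0$ such that $E_{3n+j}=-a_j\,e^{-2\pi n/s_1}(1+O(e^{-\sigma n}))$ for $j=0,1,2$. In particular $E_{n+3}/E_n\to e^{-2\pi/s_1}$.
\end{enumerate}
\end{theorem}

Thus, for spherically symmetric potentials, \eqref{law} holds in each active sector. If $m_3\le m<m_*$, it holds for the sequence of all distinct negative eigenvalues of $H$. The constants $c_l$ are the three-body parameters of the physics literature. Under the hypotheses of \cite{BT}, \eqref{count} shows that $\mathcal C(m)$ is the constant of that paper.

\begin{theorem}\label{th2}
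Consider three identical bosons of unit mass, interacting through an even potential $v$ which satisfies $(A_1)$ and $(A_2)$ with $\mu=1/2$. Then their negative eigenvalues, repeated according to multiplicity, satisfy
\[
E_n=-c\,e^{-2\pi n/s_0}\big(1+O(e^{-\sigma n})\big)
\]
for some $c,\sigma>0$. Here $s_0\simeq1.00624$ is the positive root of $\sqrt3\,s\cosh\frac{\pi s}2=8\sinh\frac{\pi s}6$.
\end{theorem}

In the proofs we use mass-scaled Jacobi coordinates. For $\{j,k\}=\{1,2\}$ put
\[
x_j=\sqrt{2\mu}\,(q_j-q_3),\qquad y_j=\sqrt{\frac{2(m+1)}{m+2}}\Big(q_k-\frac{q_j+mq_3}{m+1}\Big),
\]
and let $x_3=q_1-q_2$, $y_3=\sqrt{4m/(m+2)}\,\big(q_3-\frac{q_1+q_2}2\big)$. Each pair $(x_j,y_j)$ is an orthonormal system of coordinates for $X\in\R^6$, and
\begin{equation}\label{rot}
x_2=\cos\gamma\;x_1+\sin\gamma\;y_1,\qquad y_2=\sin\gamma\;x_1-\cos\gamma\;y_1 .
\end{equation}
The exchange of the fermions interchanges $(x_1,y_1)$ and $(x_2,y_2)$, and maps $(x_3,y_3)$ to $(-x_3,y_3)$. We have
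\[
H=-\Delta_X+\sum_{j=1}^3V_j(x_j),\qquad V_1=V_2=V:=v(\cdot/\sqrt{2\mu}),\quad V_3=v_{12}.
\]
We rescale $\varphi$ so that $(-\Delta+V)\varphi=0$ and $|x|\varphi(x)\to1$, and we fix
\[
0<\delta<\min\{1/2,\;b-2\}.
\]
The letter $C$ denotes positive constants which may change from line to line.

\section{Two-particle subsystems}\label{s:two}

Put $\varrho(x)=\varphi(x)-|x|^{-1}$ and, for $x\ne0$, $\mathfrak r=|\varrho|+|x||\nabla\varrho|+|x|^2|\nabla^2\varrho|$.

\begin{lemma}\label{l:phi}
The function $\varphi$ is of class $C^1$ and satisfies
\begin{equation}\label{phi1}
\frac{C^{-1}}{1+|x|}\le\varphi(x)\le\frac C{1+|x|},\qquad |x||\nabla\varphi(x)|\le C\varphi(x).
\end{equation}
Moreover, for $\rho\ge1$,
\begin{equation}\label{phi2}
\int_{|x|<1}\big(\rho\,\mathfrak r(\rho x)\big)^2dx\le C\rho^{-2\delta}.
\end{equation}
\end{lemma}

\begin{proof}
By elliptic regularity $\varphi\in W^{2,p}_{\rm loc}$ for all $p<\infty$, so $\varphi\in C^1$. Taking the real part, we may assume that $\varphi$ is real. Its negative part $\varphi_-$ has compact support. Testing the equation with $\varphi_-$ shows that the quadratic form of $-\Delta+V\ge0$ vanishes on $\varphi_-$. Hence $\varphi_-$ is a nonnegative solution with compact support, and it is zero by the Harnack inequality. The same inequality then gives $\varphi>0$.

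By Liouville's theorem, $\varphi(x)=-\frac1{4\pi}\int|x-x'|^{-1}(V\varphi)(x')\,dx'$, where $|V\varphi|\le C(1+|x|)^{-1-b}$. For $|x'|<|x|/2$ we have $\big||x-x'|^{-1}-|x|^{-1}\big|\le C|x'|^\delta|x|^{-1-\delta}$, and the region $|x'|>|x|/2$ contributes $O(|x|^{1-b})$. Therefore $\varrho=O(|x|^{-1-\delta})$ at infinity. Since $\Delta\varrho=V\varphi=O(|x|^{-3-\delta})$, interior estimates on dyadic shells give
\[
|x||\nabla\varrho|=O(|x|^{-1-\delta}),\qquad\int_{R<|x|<2R}\mathfrak r^2\,dx\le CR^{1-2\delta}\quad(R\ge1).
\]
This proves \eqref{phi1}. Also $\mathfrak r$ is square integrable near the origin, so $\int_{|x|<\rho}\mathfrak r^2\le C\rho^{1-2\delta}$. This is \eqref{phi2}.
\end{proof}

For $\rho\ge1$ we write $\varphi_\rho(x)=\rho\varphi(\rho x)$, $\varrho_\rho(x)=\rho\varrho(\rho x)$ and
\[
h^{(j)}_\rho[f]=\int_{\R^3}\big(|\nabla f|^2+\rho^2V_j(\rho x)|f|^2\big)dx .
\]

\begin{lemma}\label{l:two}
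There is $C$ with the following property. Let $\rho\ge1$ and $0<\tau\le r_0\le1$, and let $f\in H^1(\R^3)$ be supported in $|x|\le r_0$. If $j=3$, assume also that $f$ is odd. Then
\begin{gather}
\int|x|^2|\nabla f|^2\le Cr_0^2\,h^{(j)}_\rho[f]+C\|f\|^2,\label{t1}\\
\int_{|x|>\tau}|\nabla f|^2\le Ch^{(j)}_\rho[f]+C\tau^{-2}\|f\|^2,\qquad
\int_{|x|<\tau}|f|^2\le C\tau\,h^{(j)}_\rho[f].\label{t2}
\end{gather}
\end{lemma}

\begin{proof}
For $j=3$ everything follows from $h^{(3)}_\rho[f]\ge c_0\|\nabla f\|^2$ and Hardy's inequality.

For $j=1,2$ put $g=f/\varphi_\rho$. The ground state representation reads $h_\rho^{(j)}[f]=\int\varphi_\rho^2|\nabla g|^2$. By \eqref{phi1} we have $|\nabla f|\le\varphi_\rho|\nabla g|+C|f|/|x|$, which gives \eqref{t1} and the first bound in \eqref{t2}. Again by \eqref{phi1}, $|x|^2\varphi_\rho^2$ is comparable with $w(|x|)$, where $w(r)=\min\{1,\rho r\}^2$. Since $w$ is nondecreasing, for smooth $f$ and $\omega\in\Sp^2$ we get
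\[
r^2|f(r\omega)|^2\le Cw(r)\int_r^1\frac{dr'}{w(r')}\int_r^1w(r')|\partial_rg(r'\omega)|^2dr'\le C\int_0^1w(r')|\partial_rg(r'\omega)|^2dr'.
\]
Integration over $\omega$ and $r<\tau$ gives the last bound, which extends to all $f$ by density.
\end{proof}

\section{The hyperangular operator}\label{s:ang}

From now on $\rho=|X|=e^t$. To a function $\psi$ on $\R^6$ we associate the function $u$ on $\R\times\Sp^5$ defined by $\psi=e^{-2t}u$. We regard $u$ as a function of $t$ with values in the antisymmetric subspace of $L^2(\Sp^5)$, and a prime denotes $\partial_t$. Then
\begin{equation}\label{cyl}
\|\psi\|^2=\int e^{2t}\|u(t)\|^2dt,\qquad H\psi=e^{-4t}Lu,\qquad L=-\partial_t^2+B(t),
\end{equation}
where
\[
B(t)=B_0+\rho^2\sum_{j=1}^3V_j(\rho x_j),\qquad B_0=-\Delta_{\Sp^5}+4 .
\]
The operator $B(t)$ acts on antisymmetric functions and has compact resolvent. Its quadratic form is denoted by $\bb_t$.

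On $\Sp^5$ we write $|x_j|=\sin\alpha_j$ and $y_j=\cos\alpha_j\,\eta_j$, with $\eta_j\in\Sp^2$. The spheres $M_j=\{x_j=0\}\cap\Sp^5$ are pairwise disjoint. We fix $r_0>0$ so small that the tubes $\{|x_j|\le r_0\}$ are disjoint and that the constant $Cr_0^2$ in \eqref{t1} is at most $1/4$. In the $j$-th tube we use the coordinates $(x,\eta)=(x_j,\eta_j)$. The volume element is $(1-|x|^2)^{1/2}dx\,d\eta$, and
\begin{equation}\label{tube}
B_0=-\Delta_x+(x\cdot\nabla_x+2)^2-\frac{\Delta_\eta}{1-|x|^2},\qquad
|\nabla_{\Sp^5}f|^2=|\nabla_xf|^2-|x\cdot\nabla_xf|^2+\frac{|\nabla_\eta f|^2}{1-|x|^2}.
\end{equation}
Let $\zeta$ be a smooth function with $\zeta(r)=1$ for $r\le r_0/2$ and $\zeta(r)=0$ for $r\ge r_0$.

We begin with the properties of the functions \eqref{lam}.

\begin{lemma}\label{l:lam}
\begin{enumerate}[a)]
\item $g_{l,\nu}>0$ on $[0,\pi/2)$. The function $\lambda_l(\nu)$ is continuous and strictly increasing in $\nu<1$, and strictly decreasing in $l$. It tends to zero as $l\to\infty$ or $\nu\to-\infty$.
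\item For $l\ge1$, $\lambda_l(0)$ decreases continuously and strictly from $+\infty$ to $0$ as $m$ runs from $0$ to $\infty$. Formula \eqref{lam1} holds.
\item $\mathcal C(m)\sim\frac{\Omega^3}{6\pi}(2m)^{-3/2}$ as $m\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Consider $-d^2/d\alpha^2+l(l+1)\cos^{-2}\alpha$ with the Neumann condition at $0$ and the Dirichlet condition at $\pi/2$. Its ground state is $\cos^{l+1}\alpha$, with eigenvalue $(l+1)^2\ge1$. The function $g_{l,\nu}$ is its Green function at energy $\nu$ with pole at $0$. It is therefore positive and continuous in $\nu$, and by the resolvent identity it decreases strictly when the potential increases. For $k>0$ the maximum principle gives
\begin{equation}\label{gup}
g_{l,\nu}(\gamma)\le\frac{e^{-k\gamma}}k\qquad\text{if }\ l(l+1)-\nu\ge k^2 ,
\end{equation}
and the two limits follow.

b) For $g=g_{l,0}$ we have $\big(\cos^2\alpha\,(g/\cos\alpha)'\big)'=(g''+g)\cos\alpha>0$, and $\cos^2\alpha\,(g/\cos\alpha)'$ vanishes at $\pi/2$. Hence $g/\cos\alpha$ is decreasing, and so $\lambda_l(0)$ is strictly decreasing in $\gamma$. The limits follow from \eqref{g}. For \eqref{lam1} one checks that
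\[
g_{1,-s^2}(\alpha)=\frac{s\cosh s(\frac\pi2-\alpha)-\tan\alpha\,\sinh s(\frac\pi2-\alpha)}{(1+s^2)\sinh(\pi s/2)}.
\]

c) Let $\gamma<1$, $\beta=\sqrt\gamma$ and $k'=k/\cos\beta$. The maximum principle on $[0,\beta]$ gives
\begin{equation}\label{glow}
g_{l,-s^2}(\gamma)\ge\frac{\sinh k'(\beta-\gamma)}{k'\cosh k'\beta}\qquad\text{if }\ l(l+1)+s^2\le k^2 .
\end{equation}
Take $k=a/\gamma$ with $a>0$ fixed. After division by $\sin\gamma\cos\gamma$, the right sides of \eqref{gup} and \eqref{glow} both tend to $e^{-a}/a$ as $\gamma\to0$. Put $s_l=0$ for odd $l\notin I$. If $0<a_-<\Omega<a_+$ and $\gamma$ is small, it follows that for all odd $l$
\[
\big(a_-^2\gamma^{-2}-l(l+1)\big)_+\le s_l^2\le\big(a_+^2\gamma^{-2}-l(l+1)\big)_+ .
\]
Since $\sum_{l\text{ odd}}(2l+1)(k^2-l(l+1))_+^{1/2}\sim k^3/3$ as $k\to\infty$, and $\gamma^2\sim2m$, the claim follows.
\end{proof}

Let $l_+$ be the smallest odd integer not in $I$. We fix $\nu_+\in(0,1)$ with $\lambda_{l_+}(\nu_+)<1$. By lemma \ref{l:lam}, the only solutions of $\lambda_l(\nu)=1$ with $l$ odd and $\nu\le\nu_+$ are $\nu=-s_l^2$, $l\in I$.

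The following class of functions encodes the zero-range interaction with infinite scattering length.

\begin{definition}
$\D$ is the space of antisymmetric $F\in C^\infty(\Sp^5\setminus(M_1\cup M_2))$ which near $M_1$ have the form
\begin{equation}\label{BP}
F=\frac{F_0(\eta)}{|x|}+|x|F_1(x,\eta)+F_2(x,\eta),\qquad F_0,F_1,F_2\text{ smooth},\quad F_2(0,\eta)=0 .
\end{equation}
For $F\in\D$, $B_\infty F$ is the function $B_0F$ computed pointwise outside $M_1\cup M_2$.
\end{definition}

By \eqref{tube}, $B_\infty F=O(|x|^{-1})$ near $M_1$ and $M_2$, so $B_\infty F\in L^2(\Sp^5)$.

For a spherical harmonic $Y$ of degree $l$ and $\nu<1$ put
\[
U_j=\frac{g_{l,\nu}(\alpha_j)\,Y(\eta_j)}{\sin\alpha_j\cos\alpha_j},\qquad\Phi_{\nu,Y}=U_1-U_2 .
\]
At $\alpha=\pi/2$, $g_{l,\nu}$ is $\cos^{l+1}\alpha$ times an analytic function of $\cos^2\alpha$. Hence $U_j$ is smooth outside $M_j$. Separation of variables and \eqref{tube} give, in the sense of distributions,
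\begin{equation}\label{src}
(B_0-\nu)U_j=4\pi g_{l,\nu}(0)\,Y\,\delta_{M_j}.
\end{equation}
By \eqref{rot}, on $M_1$ we have $\alpha_2=\gamma$ and $\eta_2=-\eta_1$. Thus $U_2=(-1)^l\lambda_l(\nu)Y(\eta_1)$ on $M_1$. Furthermore $|x|U_1/Y$ is an analytic function of $|x|$ near zero, of the form $g_{l,\nu}(0)-|x|+O(|x|^2)$. Splitting it into its even and odd parts, we see that near $M_1$
\begin{equation}\label{exp}
\Phi_{\nu,Y}=\frac{g_{l,\nu}(0)Y(\eta)}{|x|}-\big(1+(-1)^l\lambda_l(\nu)\big)Y(\eta)+|x|F_1+F_2,
\end{equation}
with $F_1,F_2$ as in \eqref{BP}. In particular, if $l\in I$, then $\Phi=\Phi_{-s_l^2,Y}$ belongs to $\D$ and $B_\infty\Phi=-s_l^2\Phi$.

The map $Y\mapsto\Phi_{-s_l^2,Y}$ is injective and commutes with the rotations of $\R^3$. By Schur's lemma it is a multiple of an isometry. We use it to identify $\E_l$, and hence $\E$, with a subspace of $\D\subset L^2(\Sp^5)$. Then $B_\infty=-S^2$ on $\E$. The orthogonal projection onto $\E$ is denoted by $\Pi$.

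\begin{lemma}\label{l:class}
Let $\nu\le\nu_+$ and let $\Phi\in L^2(\Sp^5)$ be antisymmetric. If $\langle(B_\infty-\nu)F,\Phi\rangle=0$ for all $F\in\D$, then $\Phi\in\E$.
\end{lemma}

\begin{proof}
The hypothesis defines a closed rotation invariant subspace, so we may assume that $\Phi\ne0$ has a definite total angular momentum $l$.

The class $\D$ contains all smooth antisymmetric functions vanishing on $M_1\cup M_2$. Since $\Phi$ is antisymmetric, the distribution $(B_0-\nu)\Phi$ annihilates every smooth function vanishing on $M_1\cup M_2$. It is therefore of the form $\xi\delta_{M_1}-\xi\delta_{M_2}$, with $\xi$ a distribution on $\Sp^2$. This $\xi$ has angular momentum $l$, so it is a spherical harmonic of degree $l$. As $\nu<4$, the operator $B_0-\nu$ is injective on distributions. Thus \eqref{src} gives $\Phi=\Phi_{\nu,Y}$ for some $Y\neq0$.

Now take
\[
F=\zeta(|x_1|)\frac{Y(\eta_1)}{|x_1|}-\zeta(|x_2|)\frac{Y(\eta_2)}{|x_2|}\in\D .
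\]
We apply Green's formula outside the tubes $|x_1|<\tau$, $|x_2|<\tau$, and let $\tau\to0$. The two tubes give equal contributions. With $r=|x|$, \eqref{exp} yields
\[
r^2\big(\bar F\partial_r\Phi-\Phi\,\partial_r\bar F\big)=-\big(1+(-1)^l\lambda_l(\nu)\big)|Y|^2+O(r).
\]
Hence $1+(-1)^l\lambda_l(\nu)=0$. Since $\lambda_l>0$, $l$ is odd and $\lambda_l(\nu)=1$. By the choice of $\nu_+$ we conclude that $l\in I$ and $\nu=-s_l^2$.
\end{proof}

To pass from $B_\infty$ to $B(t)$ we replace the singularity $1/|x|$ by the resonance function. For $F\in\D$ and $t\ge0$ define
\[
J_tF=F+\sum_{j=1,2}\zeta(|x_j|)\,|x_j|\,\varrho_\rho(x_j)\,F .
\]

\begin{lemma}\label{l:dress}
For $F\in\D$, the function $J_tF$ is antisymmetric and belongs to $H^2(\Sp^5)$. For $t\ge0$,
\begin{equation}\label{dress}
\|J_tF-F\|+\|\partial_tJ_tF\|+\|\partial_t^2J_tF\|+\|B(t)J_tF-B_\infty F\|\le C_Fe^{-\delta t}.
\end{equation}
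\end{lemma}

\begin{proof}
It suffices to consider the tube around $M_1$ and the complement of the first two tubes. In the tube put $G=\zeta(|x|)|x|F$. By \eqref{BP}, near $x=0$ we have $G=F_0+|x|^2F_1+|x|F_2$ with $F_2(0,\eta)=0$. Hence
\begin{equation}\label{G}
G\in W^{2,\infty},\qquad|\nabla_xG|\le C|x| .
\end{equation}
Moreover
\[
J_tF=F+G\varrho_\rho=(1-\zeta)F+G\varphi_\rho .
\]
The second expression shows that $J_tF\in H^2$. The first shows that $J_tF-F$ and its first two $t$-derivatives are bounded pointwise by $C\rho\,\mathfrak r(\rho x)$. By \eqref{phi2} this gives the first three bounds.

For $x\ne0$ we have $\Delta\varrho_\rho=\rho^2V(\rho x)\varphi_\rho$. Therefore, by \eqref{tube},
\begin{align*}
\big(B_0+\rho^2V(\rho x)\big)J_tF-B_\infty F={}&\rho^2V(\rho x)(1-\zeta)F-2\nabla_xG\cdot\nabla\varrho_\rho-(\Delta_xG)\varrho_\rho\\
&+\Big((x\cdot\nabla_x+2)^2-\frac{\Delta_\eta}{1-|x|^2}\Big)(G\varrho_\rho).
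\end{align*}
The first term on the right is $O(\rho^{2-b})$. By \eqref{G} the others are bounded by $C\rho\,\mathfrak r(\rho x)$, and \eqref{phi2} applies again.

Outside its own tube, each potential $\rho^2V_j(\rho x_j)$ is $O(\rho^{2-b})$. It remains to consider $V_3$ in the third tube. There $J_tF=F$ is smooth and odd in $x_3$, so
\[
\rho^2|V_3(\rho x_3)F|\le C\rho^2(\rho|x_3|)^{-2-\delta}|x_3|=C\rho^{-\delta}|x_3|^{-1-\delta}.
\]
The last function is square integrable because $\delta<1/2$.
\end{proof}

\begin{lemma}\label{l:comp}
The operators $B(t)$, $t\ge0$, are uniformly bounded from below. If $t_k\ge0$, $\|u_k\|=1$ and $\sup_k\bb_{t_k}[u_k]<\infty$, then $(u_k)$ has a subsequence converging in $L^2(\Sp^5)$.
\end{lemma}

\begin{proof}
Choose a smooth partition $\sum_{j=0}^3\chi_j^2=1$. For $j\ge1$, $\chi_j$ is a function of $|x_j|$, supported in the $j$-th tube and equal to one near $M_j$. The IMS localization formula gives $\bb_t[u]\ge\sum_j\bb_t[\chi_ju]-C\|u\|^2$.

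Since $\rho^2|V_j(\rho x)|\le C|x|^{-2}$, we have $\bb_t[\chi_0u]\ge\|\chi_0u\|_{H^1}^2-C\|u\|^2$.

Let $f=\chi_ju$ with $j\ge1$. For $j=3$ this function is odd in $x$. We use \eqref{tube}, the inequality $(1-|x|^2)^{3/2}\ge1-2|x|^2$, and the bound $\rho^2|V_j(\rho x)|\,|x|^2\le C$. They give
\begin{align*}
\bb_t[f]&\ge\int h_\rho^{(j)}[f(\cdot,\eta)]\,d\eta-2\iint|x|^2|\nabla_xf|^2dx\,d\eta+\iint|\nabla_\eta f|^2dx\,d\eta-C\|f\|^2\\
&\ge\frac12\int h_\rho^{(j)}[f(\cdot,\eta)]\,d\eta+\iint|\nabla_\eta f|^2dx\,d\eta-C\|f\|^2,
\end{align*}
where the second step follows from \eqref{t1} and the choice of $r_0$. This proves the lower bound.

By \eqref{t2}, for each small $\tau$ the sequence $u_k$ is bounded in $H^1$ outside the tubes of radius $\tau$. Its squared $L^2$ norm inside these tubes is at most $C\tau$, uniformly in $k$. Rellich's theorem concludes the proof.
\end{proof}

Compactness gives no rate of convergence, but it tells us the number of low eigenvalues. The rate is then supplied by lemma \ref{l:dress}.

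\begin{proposition}\label{p:low}
For all large $t$,
\begin{equation}\label{low}
B(t)\ge-S^2\Pi+\nu_+(1-\Pi)-Ce^{-\delta t}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\Pi(t)$ be the spectral projection of $B(t)$ for $(-\infty,\nu_+]$. We claim that its rank is at most $d$ for large $t$. Otherwise there are $t_k\to\infty$ and, for each $k$, $d+1$ orthonormal eigenfunctions of $B(t_k)$ with eigenvalues at most $\nu_+$. By lemma \ref{l:comp}, along a subsequence the eigenvalues converge and the eigenfunctions converge in $L^2$. We test the eigenvalue equations with $J_{t_k}F$, $F\in\D$, and use \eqref{dress}. The limits then satisfy the hypothesis of lemma \ref{l:class}. So they are $d+1$ orthonormal vectors in $\E$, which is impossible.

Put $D(t)=\min\{B(t),\nu_+\}$ and $D=-S^2\Pi+\nu_+(1-\Pi)$. The operators $D(t)$ are uniformly bounded. For a unit vector $\Phi\in\E_l$, the spectral theorem and \eqref{dress} give
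\[
\|(D(t)+s_l^2)J_t\Phi\|+\nu_+\|(1-\Pi(t))J_t\Phi\|\le2\|(B(t)+s_l^2)J_t\Phi\|\le Ce^{-\delta t}.
\]
Hence $(D(t)-D)\Pi$ and $(1-\Pi(t))\Pi$ are $O(e^{-\delta t})$ in norm. The second estimate and the claim show that $\Pi(t)$ has rank exactly $d$ for large $t$. For projections of equal finite rank, $\|\Pi(t)(1-\Pi)\|=\|(1-\Pi(t))\Pi\|$. Therefore
\[
(D(t)-D)(1-\Pi)=(D(t)-\nu_+)\,\Pi(t)(1-\Pi)=O(e^{-\delta t}).
\]
We conclude that $B(t)\ge D(t)\ge D-Ce^{-\delta t}$.
\end{proof}

\begin{proposition}\label{p:upper}
For every $m>0$ and $-1\le z<0$ we have $N(z)\le\mathcal C(m)|\log|z||+C$.
\end{proposition}

\begin{proof}
Write $z=-\kappa^2$ with $\kappa=e^{-R}$. Fix $T$ so large that \eqref{low} holds for $t\ge T$ and $Ce^{-\delta T}\le\nu_+$. We use Neumann bracketing on the sphere $|X|=e^T$. The ball contributes a number of eigenvalues bounded independently of $z$. Outside the ball, an integration by parts in $t$ gives
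\[
\int_{|X|>e^T}\Big(|\nabla\psi|^2+\big(\textstyle\sum_jV_j+\kappa^2\big)|\psi|^2\Big)dX=2\|u(T)\|^2+\int_T^\infty\big(\|u'\|^2+\bb_t[u]+\kappa^2e^{2t}\|u\|^2\big)dt .
\]
We drop the boundary term and insert \eqref{low}. The contribution of $(1-\Pi)u$ is nonnegative. There remain, for each $l\in I$, $2l+1$ copies of the scalar form
\[
\int_T^\infty\Big(|f'|^2+\big(\kappa^2e^{2t}-s_l^2-Ce^{-\delta t}\big)|f|^2\Big)dt .
\]
Its potential is nonnegative for $t\ge T':=R+T+\log(1+s_l)$. We decouple again at $T'$ and drop the term $\kappa^2e^{2t}$ on $[T,T']$. By Sturm's theorem, the number of negative eigenvalues exceeds by at most $3$ the number of zeros in $[T,T']$ of a fixed real solution $y\neq0$ of
\[
y''+(s_l^2+Ce^{-\delta t})y=0 .
\]
If $s_l>0$, the Pr\"ufer angle defined by $\tan\vartheta=s_ly/y'$ satisfies $\vartheta'=s_l+O(e^{-\delta t})$. So there are $s_lR/\pi+O(1)$ zeros. If $s_l=0$, the number of zeros is bounded, since $Ce^{-\delta t}\le1/(4t^2)$ for large $t$. As $R=\frac12|\log|z||$, the proposition follows.
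\end{proof}

\section{Zero-energy solutions}\label{s:zero}

In this section and the next we assume $m<m_*$, except in the proof of part i). We regard $J_t$ as an operator from $\E$ to $L^2(\Sp^5)$, with adjoint $J_t^*$, and we write $(Jf)(t)=J_tf(t)$. The norm of $L^2(\R\times\Sp^5)$, or of $L^2(\R;\E)$, is denoted by $\tn{\cdot}$. We fix a smooth function $\chi$ with $\chi(t)=0$ for $t\le0$ and $\chi(t)=1$ for $t\ge1$, and put $\chi_T(t)=\chi(t-T)$. Finally we fix $\eps>0$ such that
\[
2\eps<\delta,\qquad4\eps^2\le\nu_+ .
\]

Lemma \ref{l:dress} has two consequences for $t\ge0$. If $f$ is a smooth $\E$-valued function, then $Jf\in H^2_{\rm loc}$ and
\begin{equation}\label{LJ}
\|LJf+J(f''+S^2f)\|\le Ce^{-\delta t}\big(\|f\|+\|f'\|\big).
\end{equation}
If $u\in H^2_{\rm loc}$ and $p=J^*u$, then $p''=J^*u''+2(J')^*u'+(J'')^*u$ and $u''=Bu-Lu$. Also $J^*Bu=(BJ)^*u=-S^2p+O(e^{-\delta t})\|u\|$. Hence
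\begin{equation}\label{peq}
\|p''+S^2p\|\le C\|Lu\|+Ce^{-\delta t}\big(\|u\|+\|u'\|\big).
\end{equation}

The next lemma shows that $u$ is controlled by its finite-dimensional component $J^*u$.

\begin{lemma}\label{l:energy}
There are $T_0>0$ and $C$ with the following property. Let $u\in H^2_{\rm loc}(\R\times\Sp^5)$ be antisymmetric and vanish for $t\le T_0$. Let $\theta(t)>0$ be locally Lipschitz with $|\theta'|\le\eps\theta$. If $\theta u$ and $\theta Lu$ are in $L^2$, then
\[
\tn{\theta u}+\tn{\theta u'}\le C\big(\tn{\theta Lu}+\tn{\theta J^*u}\big).
\]
\end{lemma}

\begin{proof}
By \eqref{dress}, $\|\Pi u\|\le\|J_t^*u\|+Ce^{-\delta t}\|u\|$. So \eqref{low} gives, for $t\ge T_0$ large,
\[
\bb_t[u]\ge\tfrac12\nu_+\|u\|^2-C\|J_t^*u\|^2 .
\]
Let $\vartheta=\theta\,(1-\chi_n)$. Integrating by parts,
\[
\operatorname{Re}\int\vartheta^2\langle u,Lu\rangle\,dt=\int\Big(\|(\vartheta u)'\|^2-\vartheta'^2\|u\|^2+\vartheta^2\bb_t[u]\Big)dt .
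\]
We let $n\to\infty$, using $\theta u\in L^2$, and obtain
\[
\tn{(\theta u)'}^2+\big(\tfrac12\nu_+-\eps^2\big)\tn{\theta u}^2\le\tn{\theta u}\,\tn{\theta Lu}+C\tn{\theta J^*u}^2 .
\]
Since $\eps^2\le\nu_+/4$, the lemma follows.
\end{proof}

We also need an elementary fact. Suppose that $p''+S^2p=k$ on $(T,\infty)$, with $e^{\eps t}k\in L^2$. Then
\begin{equation}\label{ode}
p=f+\tilde p,\qquad f\in\Z,\qquad\|e^{\eps t}\tilde p\|_{L^2(T,\infty)}\le\eps^{-2}\|e^{\eps t}k\|_{L^2(T,\infty)} .
\end{equation}
Indeed, take $\tilde p(t)=\int_t^\infty S^{-1}\sin(S(t'-t))k(t')\,dt'$. The kernel is bounded by $t'-t$, also when some $s_l$ is zero, and Young's inequality applies. Note that no nonzero $f\in\Z$ is square integrable at $+\infty$.

Let $\mathcal X$, $\mathcal Y$, $\mathcal Y'$ be the spaces of antisymmetric functions on $\R^6$ which are square integrable with the weights
\[
(1+|X|)^{2\eps-2},\qquad(1+|X|)^{2\eps+2},\qquad(1+|X|)^{-2\eps-2},
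\]
respectively. The space $\mathcal Y'$ is dual to $\mathcal Y$. By \eqref{cyl}, on $t>0$ the conditions $\psi\in\mathcal X$, $H\psi\in\mathcal Y$ and $\psi\in\mathcal Y'$ mean that $e^{\eps t}u$, $e^{\eps t}Lu$ and $e^{-\eps t}u$, respectively, are in $L^2$. Let $\mathcal K$ be the space of distributional solutions $\psi\in\mathcal Y'$ of $H\psi=0$. Its elements are in $H^2_{\rm loc}(\R^6)$.

\begin{lemma}\label{l:asym}
For each $\psi=e^{-2t}u\in\mathcal K$ there is a unique $f_\psi\in\Z$ such that $\tilde u=u-Jf_\psi$ satisfies
\begin{equation}\label{rem}
\int_0^\infty e^{2\eps t}\big(\|\tilde u\|^2+\|\tilde u'\|^2\big)dt<\infty .
\end{equation}
It is already determined by the condition $e^{\eps t}(u-f_\psi)\in L^2((0,\infty)\times\Sp^5)$.
\end{lemma}

\begin{proof}
Lemma \ref{l:energy}, applied to $\chi_{T_0}u$ with $\theta=e^{-\eps t}$, shows that $e^{-\eps t}u'\in L^2$ on $t>0$. Put $p=J^*u$. Since $2\eps<\delta$, \eqref{peq} gives $e^{\eps t}(p''+S^2p)\in L^2$. By \eqref{ode} there is $f\in\Z$ with $e^{\eps t}(p-f)\in L^2$.

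Let $w=\chi_{T_0}(u-Jf)$. Since $f$ grows at most linearly, \eqref{LJ} and \eqref{dress} show that $e^{\eps t}Lw$ and $e^{\eps t}J^*w$ are in $L^2$. Also $e^{-\eps t}w\in L^2$. We apply lemma \ref{l:energy} to $w$ with $\theta_n=\min\{e^{\eps t},e^{\eps(2n-t)}\}$. The right side is bounded uniformly in $n$, and monotone convergence gives \eqref{rem}.

The last statement and the uniqueness follow from $Jf-f=O((1+t)e^{-\delta t})$.
\end{proof}

\begin{lemma}\label{l:fred}
Let $\phi\in\mathcal Y$ satisfy $\langle\psi,\phi\rangle=0$ for all $\psi\in\mathcal K$. Then $\phi=H\psi_1$ for some $\psi_1\in\mathcal X$.
\end{lemma}

\begin{proof}
Consider $H$ as a closed operator from $\mathcal X$ to $\mathcal Y$, with domain $\{\psi\in\mathcal X:H\psi\in\mathcal Y\}$. The domain contains the antisymmetric test functions, so the annihilator of the range is contained in $\mathcal K$. It is thus enough to show that the range is closed.

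Let $u$ vanish for $t\le T$, where $T\ge T_0$, and let $e^{\eps t}u$ and $e^{\eps t}Lu$ be in $L^2$. By lemma \ref{l:energy}, also $e^{\eps t}u'\in L^2$. In the decomposition \eqref{ode} of $p=J^*u$ we have $f=0$, because $p\in L^2$. Hence \eqref{peq} gives
\[
\tn{e^{\eps t}J^*u}\le C\tn{e^{\eps t}Lu}+Ce^{-\delta T}\big(\tn{e^{\eps t}u}+\tn{e^{\eps t}u'}\big),
\]
with $C$ independent of $T$. We fix $T$ large and combine this with lemma \ref{l:energy}. The result is $\tn{e^{\eps t}u}\le C\tn{e^{\eps t}Lu}$.

For $\psi=e^{-2t}u$ in the domain we apply this estimate to $\chi_Tu$, and we bound the commutator $[L,\chi_T]u$ by the interior elliptic estimate. We obtain
\[
\|\psi\|_{\mathcal X}\le C\|H\psi\|_{\mathcal Y}+C\|\psi\|_{L^2(|X|<e^{T+2})}.
\]
The restriction to the ball is compact with respect to the graph norm. An estimate of this form implies that the range is closed (Peetre's lemma).
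\end{proof}

\begin{proposition}\label{p:lag}
The space $\Lag=\{f_\psi:\psi\in\mathcal K\}$ is Lagrangian. If $v$ and $v_{12}$ are spherically symmetric, it is invariant under rotations.
\end{proposition}

\begin{proof}
Let $\psi_i=e^{-2t}u_i\in H^2_{\rm loc}(\R^6)$, $i=1,2$. Green's formula reads
\[
\int_{|X|<e^T}\big(\bar\psi_1H\psi_2-\overline{H\psi_1}\,\psi_2\big)dX=\langle u_1'(T),u_2(T)\rangle-\langle u_1(T),u_2'(T)\rangle .
\]
Suppose that $u_i-Jf_i$ satisfies \eqref{rem} for some $f_i\in\Z$. By \eqref{dress}, the right side differs from $W(f_1,f_2)$ by an integrable function of $T>0$. So it tends to $W(f_1,f_2)$ along a sequence $T\to\infty$. Taking $\psi_1,\psi_2\in\mathcal K$ we find $\Lag\subset\Lag^\perp$.

Conversely, let $f\in\Lag^\perp$ and put $\psi_2=e^{-2t}\chi Jf$. By \eqref{LJ}, $H\psi_2\in\mathcal Y$. For every $\psi\in\mathcal K$, Green's formula gives $\langle\psi,H\psi_2\rangle=W(f_\psi,f)=0$. By lemma \ref{l:fred}, $H\psi_2=H\psi_1$ for some $\psi_1\in\mathcal X$. Then $\psi_2-\psi_1\in\mathcal K$, and $f_{\psi_2-\psi_1}=f$ by the last statement of lemma \ref{l:asym}. Hence $f\in\Lag$.

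The same statement shows that $\psi\mapsto f_\psi$ commutes with the rotations whenever $H$ does.
\end{proof}

\section{Proof of theorem \ref{th1}}\label{s:proof}

We first describe the spectrum of the model. Let $K_{is}$ be the Macdonald function. It decays exponentially at infinity, together with its derivative. For $s\ge0$ and $0<x\le1$,
\begin{equation}\label{bessel}
K_{is}(x)=k_s(\log x)+O\big(x^2(1+|\log x|)\big),
\end{equation}
and the expansion can be differentiated with respect to $\log x$ (see \cite[\S\S10.31, 10.45]{NIST}). Here $k_s$ is a nonzero real solution of $k''+s^2k=0$, and $k_0(t)=-t+\mathrm{const}$.

The negative spectrum of $H_\Lag$ is discrete. Its eigenfunctions with eigenvalue $-\kappa^2$, $\kappa=e^{-R}$, are the functions
\begin{equation}\label{eig}
f(t)=\sum_{l\in I}K_{is_l}(\kappa e^t)\,\Phi_l,\quad\Phi_l\in\E_l,\qquad\text{such that}\qquad f_0(t):=\sum_{l\in I}k_{s_l}(t-R)\,\Phi_l\in\Lag .
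\end{equation}

Call $\Lag$ \emph{diagonal} if $\Lag=\bigoplus_{l\in I}y_l\,\E_l$, where each $y_l$ is a nonzero real solution of $y''+s_l^2y=0$. In this case \eqref{eig} requires that $k_{s_l}(\cdot-R)$ be proportional to $y_l$ whenever $\Phi_l\ne0$. If $s_l>0$, this determines $s_lR$ modulo $\pi$. So the $l$-th component of $H_\Lag$ has the negative eigenvalues
\begin{equation}\label{diag}
-\tilde c_l\,e^{-2\pi n/s_l},\qquad n\in\mathbb Z,
\end{equation}
for some $\tilde c_l>0$, each of multiplicity $2l+1$. If $s_l=0$, there is at most one value of $R$.

The resolvents of two self-adjoint realizations of \eqref{model} differ by an operator of rank at most $d$. Comparing with a diagonal one, we find that for every Lagrangian $\Lag$
\begin{equation}\label{Ntilde}
\tilde N(z):=\#\{n:\tilde E_n<z\}=\mathcal C(m)|\log|z||+O(1).
\end{equation}

From now on $\Lag$ is the space of proposition \ref{p:lag}. By \eqref{cyl}, the map $f\mapsto e^{-2t}f$ is an isometry from the Hilbert space of $H_\Lag$ into that of $H$.

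\begin{proposition}\label{p:quasi}
Let $\sigma=\eps/6$. Let $f$ be a normalized eigenfunction of $H_\Lag$ with eigenvalue $-\kappa^2$, where $\kappa$ is small enough. Then there is $\psi$ in the domain of $H$ such that
\begin{equation}\label{quasi}
\|(H+\kappa^2)\psi\|\le C\kappa^{2+2\sigma},\qquad\|\psi-e^{-2t}f\|\le C\kappa^{2\sigma},
\end{equation}
with $C$ independent of $f$ and $\kappa$. If the potentials are spherically symmetric and $f$ takes values in $\E_l$, then $\psi$ can be chosen with total angular momentum $l$.
\end{proposition}

\begin{proof}
Write $f$ as in \eqref{eig}. The normalization gives $\|\Phi_l\|\le C\kappa$. By \eqref{bessel}, for $0\le t\le R$,
\begin{equation}\label{fb}
\|f\|+\|f'\|+\|f_0\|+\|f_0'\|\le C\kappa R,\qquad\|f-f_0\|+\|f'-f_0'\|\le C\kappa R\,e^{2(t-R)}.
\end{equation}
Moreover $\|f\|\le C\kappa(R+|t|)$ for $t\le0$, and $\|f\|+\|f'\|\le C\kappa e^{-2(t-R)}$ for $t\ge R$.

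Fix once and for all a linear right inverse of the map $\mathcal K\ni\psi\mapsto f_\psi\in\Lag$. Let $\psi_0=e^{-2t}u_0\in\mathcal K$ be the image of $f_0$, and write $u_0=Jf_0+\tilde u$ for $t\ge0$. The space $\Lag$ is finite-dimensional, and $\|f_0(0)\|+\|f_0'(0)\|\le C\kappa R$. Therefore
\begin{equation}\label{ub}
\|\psi_0\|^2_{L^2(|X|<1)}+\int_0^\infty e^{2\eps t}\big(\|\tilde u\|^2+\|\tilde u'\|^2\big)dt\le C\kappa^2R^2 .
\end{equation}

Choose $T=2R/(2+\eps)$, so that $T+1\le R$ for small $\kappa$, and define
\[
\psi=(1-\chi_T)\,\psi_0+\chi_T\,e^{-2t}Jf .
\]
With $w=Jf-u_0=J(f-f_0)-\tilde u$ we have
\[
(H+\kappa^2)\psi=\kappa^2(1-\chi_T)\psi_0+e^{-4t}\chi_T(L+\kappa^2e^{2t})Jf-e^{-4t}\big(\chi_T''w+2\chi_T'w'\big).
\]
We estimate the three terms in $L^2(\R^6)$. Recall that the squared norm of $e^{-4t}g$ is $\int e^{-2t}\|g\|^2dt$.

By \eqref{fb} and \eqref{ub},
\begin{equation}\label{inner}
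\|(1-\chi_T)\psi_0\|\le C\kappa Re^T=CRe^{T-R},
\end{equation}
so the first term is at most $CR\kappa^2e^{T-R}$.

Since $f''+S^2f=\kappa^2e^{2t}f$, \eqref{LJ} gives $\|(L+\kappa^2e^{2t})Jf\|\le C\kappa Re^{-\delta t}$ for $t\ge0$. So the second term is at most
\[
C\kappa Re^{-(1+\delta)T}\le CR\kappa^2e^{R-(1+\eps)T}.
\]

The third term is supported in $T\le t\le T+1$. By \eqref{fb} and \eqref{ub} it is at most
\[
Ce^{-T}\kappa R\big(e^{2(T-R)}+e^{-\eps T}\big)=CR\kappa^2\big(e^{T-R}+e^{R-(1+\eps)T}\big).
\]

Our choice of $T$ gives $T-R=R-(1+\eps)T=-\eps R/(2+\eps)$. As $\eps/(2+\eps)>2\sigma$, the first bound in \eqref{quasi} follows. For the second one we write
\[
\psi-e^{-2t}f=(1-\chi_T)\psi_0-(1-\chi_T)e^{-2t}f+\chi_Te^{-2t}(Jf-f).
\]
The first two terms have norm at most $CRe^{T-R}$, by \eqref{inner} and the bounds on $f$. The last one has norm at most $CR\kappa^\delta$, by \eqref{dress}. Since both $\psi$ and $H\psi$ are in $L^2$, $\psi$ belongs to the domain of $H$.

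If the potentials are spherically symmetric, the projection onto angular momentum $l$ commutes with $H$. If $f$ takes values in $\E_l$, this projection leaves $e^{-2t}f$ fixed. So we may apply it to $\psi$ without affecting \eqref{quasi}.
\end{proof}

\begin{proof}[Proof of theorem \ref{th1} (case $m\ge m_*$)]
If $m>m_*$, then $I$ is empty. If $m=m_*$, then $I=\{1\}$ and $s_1=0$. In both cases $\mathcal C(m)=0$, and $N(z)$ is bounded by proposition \ref{p:upper}. This proves i).
\end{proof}

\begin{proof}[Proof of theorem \ref{th1} (case $m<m_*$)]
ii) Choose orthonormal eigenfunctions $f_n$ of $H_\Lag$ for the eigenvalues $\tilde E_n$. For large $n$, let $\psi_n$ be given by proposition \ref{p:quasi}. By \eqref{Ntilde} there is $M$ such that every interval $[2z,z]$, $z<0$, contains at most $M$ of the $\tilde E_n$.

Let $A$ and $n_1$ be large, to be chosen in this order, and consider the set
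\[
\mathcal U=\bigcup_{n\ge n_1}\big[\tilde E_n-A|\tilde E_n|^{1+\sigma},\ \tilde E_n+A|\tilde E_n|^{1+\sigma}\big].
\]
For $n_1$ large, a connected union of $M+1$ of these intervals would be contained in some $[2z,z]$, which is impossible. Thus each connected component $\mathcal J$ of $\mathcal U$ is the union of $k\le M$ of the intervals. Its length is $O(|\tilde E_n|^{1+\sigma})$ for each of the corresponding $k$ indices $n$.

Let $P$ be the spectral projection of $H$ for $\mathcal J$. For these indices, \eqref{quasi} and the spectral theorem give $\|(1-P)\psi_n\|\le C/A$. Hence
\[
\|P\psi_n-e^{-2t}f_n\|\le C/A+C|\tilde E_n|^\sigma<M^{-1/2}
\]
if $A$ and $n_1$ are large. The functions $e^{-2t}f_n$ are orthonormal, so the $k$ vectors $P\psi_n$ are linearly independent. Therefore $H$ has at least $k$ eigenvalues in $\mathcal J$.

It follows that the integer valued function $N(z)-\tilde N(z)$ is nondecreasing on $(\tilde E_{n_1},0)\setminus\mathcal U$. By proposition \ref{p:upper} and \eqref{Ntilde}, it is bounded from above. So it equals a constant $n_0$ for all $z\notin\mathcal U$ close to zero. This means that, near zero, $H$ has no eigenvalues outside $\mathcal U$, and that $E_{n+n_0}$ lies in the same component of $\mathcal U$ as $\tilde E_n$. This proves \eqref{match}.

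iii) Formula \eqref{count} follows from \eqref{match} and \eqref{Ntilde}. The asymptotics of $\mathcal C(m)$ was proved in lemma \ref{l:lam}.

iv) The spaces $\E_l$ carry inequivalent irreducible representations of the rotation group. Since $\Lag$ is invariant, it has the form $\bigoplus_l\ell_l\otimes\E_l$, where $\ell_l$ is a space of solutions of $y''+s_l^2y=0$. The Wronskian vanishes on $\ell_l$, so $\dim\ell_l\le1$. Equality holds because $\dim\Lag=d$. A solution with $\bar y'y-\bar yy'=0$ is a multiple of a real one. Hence $\Lag$ is diagonal.

Let $s_l>0$ and let $\tilde E$ be one of the numbers \eqref{diag}, close to zero. By proposition \ref{p:quasi}, the restriction of $H$ to angular momentum $l$ has an eigenvalue within a distance $C|\tilde E|^{1+\sigma}$ of $\tilde E$. Its multiplicity is at least $2l+1$. For fixed $l$, the eigenvalues obtained in this way are eventually distinct. Counting each of them $2l+1$ times and summing over $l$, we have found $\mathcal C(m)|\log|z||+O(1)$ orthogonal eigenfunctions with eigenvalue below $z$. By proposition \ref{p:upper}, only finitely many further independent eigenfunctions have negative eigenvalue. This proves iv), the resulting shift of the index being absorbed in $c_l$.

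v) Here $S=s_1>0$ is a scalar and $d=3$. The translation $t\mapsto t+\pi/s_1$ acts as $-1$ on $\Z$, so it preserves $\Lag$. It follows from \eqref{eig} that the negative spectrum of $H_\Lag$, with multiplicities, is invariant under multiplication by $e^{-2\pi/s_1}$. By \eqref{Ntilde} each period contains exactly three eigenvalues. Thus $\tilde E_{n+3}=e^{-2\pi/s_1}\tilde E_n$, and v) follows from \eqref{match}.
\end{proof}

\section{Three identical bosons}\label{s:bos}

\begin{proof}[Proof of theorem \ref{th2}]
Now $m=1$, $\gamma=\pi/3$ and $V_1=V_2=V_3=v$, and all functions are symmetric under the permutations of the three particles. Since $v$ is even, we may take $\varphi$ even.

We let $\D$ consist of the symmetric functions which are smooth outside $M_1\cup M_2\cup M_3$ and have the form \eqref{BP} near each $M_j$. The sum defining $J_t$ is extended to $j=1,2,3$, so that $J_t$ preserves the symmetry. In lemmas \ref{l:two}, \ref{l:dress} and \ref{l:comp} the third tube is now treated like the first, and $(A_3)$ is not needed.

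The only other change is in the zero-range eigenfunctions, which become $\Phi_{\nu,Y}=U_1+U_2+U_3$. On $M_1$ we have $\alpha_2=\alpha_3=\gamma$ and $\eta_2=\eta_3=-\eta_1$. So the constant term in \eqref{exp} is
\[
-\big(1-2(-1)^l\lambda_l(\nu)\big)Y(\eta).
\]
It can vanish only for even $l$.

Since $2\lambda_1(0)=\frac{16}\pi\big(\frac1{\sqrt3}-\frac\pi6\big)<1$, we can fix $\nu_+\in(0,1)$ with $2\lambda_1(\nu_+)<1$. By lemma \ref{l:lam}, $2\lambda_l(\nu)<1$ for $l\ge2$ and $\nu\le\nu_+$. For $l=0$ we have
\[
g_{0,-s^2}(\alpha)=\frac{\sinh s(\frac\pi2-\alpha)}{s\cosh(\pi s/2)},\qquad2\lambda_0(-s^2)=\frac8{\sqrt3}\,\frac{\sinh(\pi s/6)}{s\cosh(\pi s/2)} .
\]
Thus $2\lambda_0(0)>1$, and the only root of $2\lambda_0(\nu)=1$ is $\nu=-s_0^2$.

We therefore take $I=\{0\}$, $d=1$, $S=s_0$, and we replace $\mathcal C(m)$ by $s_0/2\pi$. Lemma \ref{l:class} holds with the same proof. In it, $(B_0-\nu)\Phi=\sum_j\xi\delta_{M_j}$, and the test function is $\sum_j\zeta(|x_j|)Y(\eta_j)/|x_j|$. Propositions \ref{p:low}--\ref{p:quasi} and the proof of \eqref{match} use the statistics only through the lemmas just discussed, so they remain valid. As $d=1$, the space $\Lag$ is diagonal. The theorem follows from \eqref{match} and \eqref{diag}.
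\end{proof}

\end{document}
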